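\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\msD}{\mathscr{D}}
\newcommand{\msE}{\mathscr{E}}
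\newcommand{\msM}{\mathscr{M}}
\newcommand{\msR}{\mathscr{R}}
\newcommand{\msT}{\mathscr{T}}
\newcommand{\msU}{\mathscr{U}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lea}{\lessapprox}
\newcommand{\leL}{\preccurlyeq}
\renewcommand{\bar}{\overline}
\renewcommand{\hat}{\widehat}
\renewcommand{\pmod}[1]{\ (\textnormal{mod } #1)}

\title{Bilinear forms with Kloosterman sums below the exponent $3/8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that bilinear forms with Kloosterman sums to an arbitrary modulus $c$ admit a power saving once both summation lengths exceed $c^{16/43+\eps}$, provided that one of the intervals starts at the origin. This is below the threshold $c^{3/8}$ of Kowalski, Michel and Sawin for prime moduli. If $c$ is prime, length $c^{31/84+\eps}$ suffices. The proof applies a finite analogue of Weber's integral twice, and then finds cancellation in the resulting short dual sums.
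\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
Consider the bilinear form
\[
\sum_{m \le N} \sum_{n \le N} \alpha_m \beta_n S(m,n;c)
\]
with Kloosterman sums and arbitrary complex coefficients. For $N \le \sqrt c$ the benchmark is
\begin{equation}\label{eq:trivial}
\|\alpha\| \|\beta\| N c^{1/2+o(1)},
\end{equation}
which is what Weil's bound gives term by term; here $\|\cdot\|$ is the $2$-norm. One can ask how much can be saved over \eqref{eq:trivial} at $N = \sqrt c$, and how small $N$ can be if any power of $c$ is to be saved. This paper is about the second question.

For general moduli, Blomer and Pascadi \cite[Theorem 1.1]{BP} obtain a power saving for $N > c^{13/28+\eps}$, following work of Pascadi \cite{P} and of Mili\'cevi\'c--Qin--Wu \cite{MQW}. For a prime modulus $p$, Kowalski--Michel--Sawin \cite{KMS1,KMS2} reach $N > p^{3/8+\eps}$. The exponent $3/8$ is the limit of the shift-by-$ab$ method as it is used there and in \cite{FKMS}. It also appears in \cite[\S 2.5]{P} as the outcome of a conjectural counting estimate in $\SL_2(\F_p)$. We go below $3/8$ for every modulus.

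\begin{theorem}\label{thm:main}
There is an absolute constant $\delta > 0$ with the following property. Let $c \in \Z_+$ and $N \in \Z \cap [1,\sqrt c]$. Let $\mI = \{1,\ldots,N\}$, and let $\mJ \subset \Z$ be any interval with $|\mJ| \le N$. Then for all complex sequences $(\alpha_m)_{m \in \mI}$, $(\beta_n)_{n \in \mJ}$ and all $a \in (\Z/c\Z)^\times$,
\begin{equation}\label{eq:main}
\mathop{\sum\sum}_{\substack{m \in \mI,\, n \in \mJ \\ (m,n,c) = 1}} \alpha_m \beta_n S(am,n;c) \ll \|\alpha\| \|\beta\| N c^{1/2+o(1)} \Big(\frac{c^{\vartheta}}{N}\Big)^{\delta},
\qquad \vartheta = \frac{16}{43} = \frac38 - \frac1{344}.
\end{equation}
One may take $\vartheta = \frac{123}{332} = \frac38 - \frac{3}{664}$ if $c$ is square-free, and $\vartheta = \frac{31}{84} = \frac38 - \frac1{168}$ if $c$ is prime. The condition $(m,n,c) = 1$ can be omitted when $\mJ = \mI$.
\end{theorem}

The first half of the proof needs nothing deeper than Weil's bound for Kloosterman sums. It already reaches the exponent $3/8$, with an explicit saving.

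\begin{theorem}\label{thm:explicit}
In the setting of Theorem \ref{thm:main}, the left-hand side of \eqref{eq:main} is
\[
\ll \|\alpha\| \|\beta\| N^{2/3} c^{5/8+o(1)} = \|\alpha\| \|\beta\| N c^{1/2+o(1)} \Big(\frac{c^{3/8}}{N}\Big)^{1/3}.
\]
Again the condition $(m,n,c) = 1$ can be omitted when $\mJ = \mI$.
\end{theorem}

\begin{remark}
For general $c$, Theorem \ref{thm:main} lowers the threshold exponent of \cite{BP} from $0.4642\ldots$ to $0.3720\ldots$. Theorem \ref{thm:explicit} is stronger than \cite[Theorem 1.1]{BP} throughout $c^{3/8} \le N \le c^{1/2}$. At $N = \sqrt c$ it saves $c^{-1/24}$ in place of $c^{-1/32}$, although the method is not designed for that range. Unlike \cite{BP}, we need one of the two intervals to start at the origin. We do not treat $N > \sqrt c$, for which see \cite{BP} and \cite[Theorem 1.2]{ESW}.
\end{remark}

\begin{remark}
One expects the bound $\|\alpha\|\|\beta\| (Nc)^{1/2+o(1)}$, and hence a power saving for all $N > c^\eps$. We are far from this. We also do not reach the exponent $1/3$, which is known for prime moduli when one sequence is constant \cite{KMS2,FKMS}. Even an optimal solution of the counting problem in \S\ref{subsec:second} would only lower $31/84$ to $11/30$.
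\end{remark}

\subsection{Sketch of the argument for prime moduli}
This subsection is informal, and nothing later depends on it. Let $c = p$, $a = 1$ and $\Kl(x) = p^{-1/2} S(x,1;p)$. After two applications of Cauchy--Schwarz, we must beat the bound $N^4$ for
\begin{equation}\label{eq:sketch}
\sum_{m \ne m' \le N} \Big| \sum_{n \le N} \Kl(mn) \Kl(m'n) \Big|^2
\approx \frac{N^2}{p} \sum_{m \ne m' \le N} \Big| \sum_{0 < |h| \le H} \Kl(mm' \bar h^2)\, e\Big(\frac{(m+m') \bar h}{p}\Big) \Big|^2,
\end{equation}
where $H = p/N$. The right-hand side comes from Poisson summation and the finite analogue of Weber's second exponential integral.

We sort the $h$ into about $N$ classes of size $\le H/N$, in each of which $\bar h/p$ is constant up to $O(1/N)$. Within a class the sum depends essentially only on $P = mm'$. By positivity we may let $P$ run through all integers up to $N^2$. The diagonal $h = h'$ then gives exactly $N^4$, and we gain on it by first cutting the range of $m$ into slightly shorter blocks. Off the diagonal, we apply Poisson summation in $P$ and Weber's identity once more. The result is $p^{3/2}$ times an average of the short sums
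\[
\mS(w,z) = \frac1K \sum_{0 < |k| \le K} \Kl(w^2 \bar k^2)\, e\Big(\frac{(2w+z^2) \bar k}{p}\Big), \qquad K = \frac{p}{N^2},
\]
over about $\Pi = H^2/N$ points $(w,z) = (\bar{hh'}, \bar h - \bar h')$ with $|z| \le H$. The trivial bound $\mS \ll 1$ suffices if $N > p^{3/8}$.

To find cancellation in $\mS$, we expand $|\mS|^6$, collect the tuples $(k_1,\ldots,k_6)$ according to $\xi = \sum \bar k_i$, and apply Cauchy--Schwarz in $(w,\xi)$. The variable $z$ disappears from one factor, and Deligne's theorem bounds that factor by $p^{1/2}$. The other factor is a weighted count of pairs of points $(w,z)$, $(w,z_1)$, and we bound it by $p$ using the geometry of numbers. So the average of $|\mS|$ is at most $(p^{3/2}/\Pi^2)^{1/12}$, and
\[
p^{3/2} \Big(\frac{N^6}{p^{5/2}}\Big)^{1/12} < N^4 \qquad \iff \qquad N > p^{31/84}.
\]

\subsection{General moduli}
Modulo the square-full part of $c$, Kloosterman sums are explicit and Weber's identity becomes a Gauss sum. We build a single kernel that covers both parts of the modulus. The variable $w$ then lives only modulo the square-free part, so the argument above weakens as the square-full part grows. We complement it with a second estimate, which exploits the shortness of $z$ and improves as the square-full part grows.

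Several ingredients have precedents. The identity behind \eqref{eq:sketch} is classical, and reflects the $\SL_2$ structure used in \cite{P,BP}. The fourth moment of singular values is also the starting point of \cite{BP}. Estimating short sums through high moments over a complete variable goes back to Burgess and Karatsuba, and Lemma \ref{lem:pairs} adapts an argument of Heath-Brown \cite{HB} on sums of two modular inverses.

\section{Notation and preliminaries}

\subsection{General notation}
All moduli and lengths below are $c^{O(1)}$. We write $A \lea B$ for $A \ll c^{o(1)} B$, and use the divisor bound freely. We put $e(t) = \exp(2\pi i t)$ and $e_q(t) = e(t/q)$. A bar over a residue denotes its inverse, and $\|\cdot\|$ applied to a matrix is the spectral norm.

Fix a Schwartz function $W \ge 0$ with $W \ge 1$ on $[-1,1]$, whose Fourier transform $\hat W(\xi) = \int W(t) e(-t\xi)\,dt$ is supported in $[-1,1]$. For $X > 0$, $P_0, \kappa \in \R$ and $x \in \Z$, Poisson summation gives
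\begin{equation}\label{eq:poisson}
\sum_{P \equiv x \pmod q} W\Big(\frac{P-P_0}{X}\Big) e_q(\kappa P) = \frac Xq \sum_{k \in \Z} \hat W\Big(\frac{(k-\kappa)X}{q}\Big) e_q\big((\kappa-k)P_0\big)\, e_q(kx).
\end{equation}

\subsection{A kernel and its correlations}
For a modulus $q$ (and likewise for $c$) we write $q = q_1q_2$ with $q_1$ square-free, $q_2$ square-full and $(q_1,q_2) = 1$. We factor $e_q = \psi_\square \prod_{p \mid q_1} \psi_p$ into primitive additive characters modulo $q_2$ and modulo the primes $p \mid q_1$. Put
\[
\Kl_p(x) := \begin{cases} p^{-1/2} \sum_{u \in \F_p^\times} \psi_p(xu + \bar u), & p \nmid x, \\ (1+1/p)^{1/2}, & p \mid x, \end{cases}
\qquad\quad
\mK_q(x) := \psi_\square(2x) \prod_{p \mid q_1} \Kl_p(x).
\]
The function $\Kl_p$ is real, and $|\Kl_p| \le 2$ by Weil's bound. For $x \in \Z/q\Z$ define $\langle x \rangle, [x] \in \Z/q\Z$ by
\[
\langle x \rangle \equiv x, \quad [x] \equiv x^2 \pmod{q_1}, \qquad\qquad \langle x \rangle \equiv x^2, \quad [x] \equiv x \pmod{q_2}.
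\]
We call $x,x'$ \emph{compatible} if $q_2$ is odd, or if $2^j \,\|\, q_2$ and $x \equiv x' \pmod{2^{j-2}}$ implies $x \equiv x' \pmod{2^j}$. Fixing the two leading binary digits modulo $2^j$ splits $\Z/q\Z$ into at most four sets of pairwise compatible residues.

\begin{lemma}[Weber's identity]\label{lem:weber}
Let $x,x' \in (\Z/q\Z)^\times$ be compatible, $h \in \Z$, $d = (h,q)$ and $d_i = (h,q_i)$. The sum
\[
\mC_q(x,x';h) := \sum_{\nu \pmod q} \mK_q(x\nu) \bar{\mK_q(x'\nu)}\, e_q(h \langle \nu \rangle)
\]
vanishes unless $x \equiv x' \pmod d$. In that case it equals
\[
\eta \sqrt{qd}\ \psi_\square\Big(-d_2\, \bar{h/d_2}\, \Big(\frac{x-x'}{d_2}\Big)^2\Big) \prod_{p \mid q_1/d_1} \psi_p\big(-(x+x')\bar h\big) \Kl_p(xx' \bar h^2),
\]
where $h/d_2$ is inverted modulo $q_2/d_2$, and $\eta \ll 1$ depends only on $h$ and $q$. In particular $\mC_q(x,x';h) \lea \sqrt{qd}$.
\end{lemma}

\begin{proof}
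The sum factors by the Chinese remainder theorem. For $p \mid q_1$ we open both Kloosterman sums. Our value of $\Kl_p(0)$ adds $1$ to the term $\nu = 0$, so the local factor is
\[
1 + \sum_{\substack{u,u' \in \F_p^\times \\ xu + x'u' + h = 0}} \psi_p(\bar u + \bar u').
\]
If $p \mid h$, this is $p \one_{x \equiv x'}$. If $p \nmid h$, the solutions are $\bar u = -\bar h x(1+\zeta)$, $\bar u' = -\bar h x'(1+\bar\zeta)$ with $\zeta \ne 0,-1$. The summand $1$ supplies the term $\zeta = -1$, and we get $\sqrt p\, \psi_p(-(x+x')\bar h) \Kl_p(xx'\bar h^2)$.

The factor at $q_2$ is $\sum_\nu \psi_\square(h\nu^2 + 2\xi\nu)$ with $\xi = x-x'$. Shifting $\nu$ by $q_2/d_2$ shows that it vanishes unless $d_2 \mid 2\xi$. If $d_2 \mid 2\xi$ but $d_2 \nmid \xi$, compatibility forces $4 \mid q_2/d_2$. Then shifting $\nu$ by $q_2/(2d_2)$ changes the sign of the sum, so it vanishes again. If $d_2 \mid \xi$, we complete the square and use $|\sum_\nu \psi_\square(h\nu^2)| \le \sqrt{2q_2d_2}$.
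\end{proof}

We call $c$ \emph{admissible} if its $2$-adic valuation is not in $\{2,3,4,5\}$. Given an integer $a$ coprime to $c$ and an interval $\mJ$ with $|\mJ| \le N$, let
\[
\bS := \big(S(am,n;c)\big)_{1 \le m \le N,\ (m,c) = 1;\ n \in \mJ}.
\]

\begin{lemma}\label{lem:kernel}
If $c$ is admissible, then $c^{-1/2}\bS$ is a sum of $\lea 1$ matrices of the following kind. Each is supported on a product set $\mI' \times \mJ'$, where its entries are $\theta_n \mK_c(\mu_m\nu_n)$ with $\theta_n \lea 1$. The integers $\mu_m$ are pairwise compatible modulo $c$, and for some integer $b$ coprime to $c$,
\[
b\langle \nu_n \rangle \equiv n \pmod c, \qquad \mu_m \equiv abm \pmod{c_1}, \qquad \mu_m^2 \equiv abm \pmod{c_2^2}.
\]
\end{lemma}

\begin{proof}
We have $S(am,n;c) = S(y,1;c)$ with $y = amn$. The normalized local factor at $p \mid c_1$ is $\Kl_p(y)$ if $p \nmid n$, and $-(p+1)^{-1/2}\Kl_p(y)$ otherwise. For $p^j \,\|\, c_2$ and a primitive character $\psi$ modulo $p^j$, Sali\'e's evaluation reads
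\[
p^{-j/2} \sum_{u \in (\Z/p^j\Z)^\times} \psi(yu + \bar u) = \sum_{\ell \in \Z_p^\times,\ \ell^2 = y} \epsilon(\ell)\, \psi(2\ell).
\]
Here $|\epsilon(\ell)| \le \sqrt2$, and $\epsilon(\ell)$ depends on $\ell$ only through its class modulo squares. See \cite[\S 12.3]{IK} for odd $p$, and \cite[\S 3.1]{MQW} for $p = 2$, $j \ge 6$.

So only $n$ coprime to $c_2$ occur. The group $G = \prod_{p \mid c_2} \Z_p^\times$ has $\lea 1$ square classes. Fix the class of $n$, represent it by an integer $b$ coprime to $c$, and choose $\nu_n \in G$ with $n = b\nu_n^2$. The square roots of $y$ in $G$ are the products $\mu\nu_n$ with $\mu^2 = abm$. We split according to the choice of $\mu$, the square classes of $\mu$ and $\nu_n$, and the compatibility class of $\mu$. Finally we prescribe $\mu_m$ and $\nu_n$ modulo $c_1$ as stated.
\end{proof}

\section{From bilinear forms to short dual sums}

In this section $M,N$ are integers with $\sqrt N \le M \le N \le c$, and $L := N/M$.

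\begin{notation}[Dual sums]\label{not:dual}
A \emph{dual datum} consists of the following objects.
\begin{itemize}
\item[$(i)$] A divisor $d \mid c$, a modulus $q \in [c/d, cd]$ with $q_1 = c_1/(d,c_1)$, and a divisor $f \mid q$. We put
\[
r := \frac qf, \quad r_1 := \frac{q_1}{(f,q_1)}, \quad f_2 := (f,q_2), \quad H := \frac{c}{dN}, \quad K := \frac{2r}{M^2}, \quad Z := \frac{2L^2q}{N},
\]
and we require $K \ge 1$.
\item[$(ii)$] Units $A \pmod q$ and $B \pmod r$, and coefficients $\eta_k$ with $|\eta_k| \le 1$.
\item[$(iii)$] A set $\mP$ of at most $4L^2H^2/N$ integer triples $(h,h',z)$, with distinct pairs $(h,h')$, such that
\begin{equation}\label{eq:P}
|h|,|h'| \le H, \quad (hh',q) = 1, \quad h' \ne \pm h, \quad |z| \le Z, \quad f_2 z hh' \equiv A(h'-h) \pmod q.
\end{equation}
\end{itemize}
With $\psi_p$ and $\Kl_p$ attached to $q$, we put $\mF(x) := \prod_{p \mid r_1} \psi_p(-2x) \Kl_p(x^2)$ and
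\[
\mS(w,z) := \frac1K \sum_{\substack{0 < |k| \le K \\ (k,r) = 1}} \eta_k\, \mF(w\bar k)\, e_r(Bz^2 \bar k),
\qquad
\msT := \sum_{(h,h',z) \in \mP} |\mS(w,z)|,
\qquad
\msR := \frac{d\sqrt r}{cM}\, \msT.
\]
In sums over $\mP$, the letter $w$ always stands for $A^2\, \bar{fhh'} \pmod{r_1}$.
\end{notation}

\begin{proposition}\label{prop:dual}
If $c$ is admissible, then
\[
\|\bS\|^4 \lea N^4c^2 \bigg( \frac MN + \frac{c^{1/2}}{M^{1/2}N} + \min\Big( \frac{c(\sqrt c + N)}{M^2N^2},\ \sup \msR \Big) \bigg),
\]
where the supremum runs over all dual data.
\end{proposition}

\begin{proof}
By Weil's bound we may assume $c^{1/2} \le M^{1/2}N$. Take one matrix from Lemma \ref{lem:kernel}, and cut $\mI'$ into $O(L)$ blocks $\mI' \cap (m_0 - M, m_0]$ with $M \le m_0 \le 2N$. Fix $n_0 \in \mJ$. For $m,m'$ in one block let
\[
\bQ(m,m') := \sum_{\nu \pmod c} \mK_c(\mu_m\nu) \bar{\mK_c(\mu_{m'}\nu)} \sum_{n \equiv b\langle\nu\rangle \pmod c} W\Big(\frac{n-n_0}{N}\Big).
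\]
By positivity, the block has squared norm $\lea \|\bQ\|$. Hence
\begin{equation}\label{eq:S-to-Q}
\|\bS\|^4 \lea N^4c^2 \max \frac{\|\bQ\|^2}{M^2N^2},
\end{equation}
with the maximum taken over all matrices and blocks.

\emph{Step 1: the first transform.} By \eqref{eq:poisson},
\[
\bQ(m,m') = \frac Nc \sum_{|h| \le c/N} \omega_h\, \mC_c(\mu_m,\mu_{m'};bh).
\]
Here and below $\omega_h \ll 1$ denotes coefficients independent of $m,m'$, which may change from line to line. Lemma \ref{lem:weber} gives $\bQ(m,m) \lea N + \sqrt c$. So the diagonal contributes $\lea M^{-2} + c/(MN)^2$ to the maximum in \eqref{eq:S-to-Q}, which is acceptable.

Let $\bQ_d$ be the off-diagonal part of $\bQ$ coming from the terms with $(h,c) = d$. Its entries vanish unless $d \mid m-m'$, so we may assume $d < M$. We replace $h$ by $dh$, and define
\[
q := \frac{c_1}{(d,c_1)} \prod_{\substack{p^j \| c_2,\ p^i \| d \\ 0 \le i < j}} p^{j+i}.
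\]
Then $c/d \le q \le cd$, and $q$ has the same prime factors as $c/d > 1$. So the new variable satisfies $0 < |h| \le H$ and $(h,q) = 1$. We claim that every nonzero entry of $\bQ_d$ has the form
\begin{equation}\label{eq:Qd}
\bQ_d(m,m') = N\sqrt{\frac dc}\ \sum_h \omega_h\, e_q\big((m+m')y_h\big)\, \mK_q(\varrho\,[y_h]), \qquad y_h \equiv A\bar h \pmod q,
\end{equation}
where $A$ is a fixed unit, and $\varrho = \varrho(m,m')$ satisfies $\langle\varrho\rangle \equiv mm' \pmod q$.

We check this prime by prime. At $p \mid q_1$, Lemma \ref{lem:weber} gives $\psi_p((m+m')y) \Kl_p(mm'y^2)$ with $y = -a\,\bar{dh}$. Passing from the character attached to $c$ to the one attached to $q$ only multiplies $y$ by a fixed unit. Now let $p^j \,\|\, c_2$ and $p^i \,\|\, d$. If $i = j$, the local phase is $1$. If $i < j$, it is $e(u \bar h (\mu_m - \mu_{m'})^2/p^{j+i})$ with a fixed unit $u$, and
\[
(\mu_m - \mu_{m'})^2 \equiv ab\,(m + m' + 2\varrho), \qquad \varrho := -\bar{ab}\,\mu_m\mu_{m'}, \qquad \varrho^2 \equiv mm' \pmod{p^{j+i}}.
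\]
This proves \eqref{eq:Qd}.

\emph{Step 2: positivity.} Put $R := \lceil M^2/m_0 \rceil$ and $X := 2Mm_0$. Then $N/(2L^2) \le R \le M$ and $RX \ll M^3$. Choose $y_h \in [0,q)$. We divide the $h$ into $O(R)$ classes with at most $\lceil H/R \rceil$ elements each, so that within a class the $y_h$ are pairwise compatible and lie in an interval $[y_0, y_0 + q/R)$. Within such a class let $\kappa_h := (y_h - y_0)/m_0 \in [0, q/M^2]$. Then
\[
e_q\big((m+m')y_h\big) = e_q\big((m+m')y_0\big)\, e_q(\kappa_h mm')\, e_q(\kappa_h m_0^2)\, e_q\big(-\kappa_h(m_0-m)(m_0-m')\big).
\]
Since $|\kappa_h(m_0-m)(m_0-m')| \le q$, the Taylor series of the last factor separates $h$ from $(m,m')$ at bounded cost.

We bound $\|\bQ_d\|^2$ by $\sum_{m,m'} |\bQ_d(m,m')|^2$ and apply Cauchy--Schwarz to the sum over classes. The product $P = mm'$ satisfies $|P - m_0^2| \le X$, and it determines $(m,m')$ up to $\lea 1$ possibilities. Therefore
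\[
\|\bQ_d\|^2 \lea \frac{dN^2R}{c} \sum_{\text{classes}}\ \sum_{\varrho \pmod q}\ \sum_{P \equiv \langle\varrho\rangle \pmod q} W\Big(\frac{P-m_0^2}{X}\Big) \Big| \sum_{h \in \text{class}} \omega_h\, e_q(\kappa_hP)\, \mK_q(\varrho\,[y_h]) \Big|^2 .
\]

\emph{Step 3: the second transform.} Write $h \sim h'$ if $h,h'$ lie in the same class. Expanding the square and using \eqref{eq:poisson}, we obtain
\begin{equation}\label{eq:second}
\|\bQ_d\|^2 \lea \frac{dN^2R}{c} \sum_{h \sim h'} \frac Xq \bigg| \sum_{|k| \le 2q/M^2} \hat W\Big(\frac{(k - \kappa_h + \kappa_{h'})X}{q}\Big) e_q(-km_0^2)\, \mC_q([y_h],[y_{h'}];k) \bigg|.
\end{equation}
The term $k = 0$ requires $h^2 \equiv h'^2 \pmod q$. As $H \le q$, it contributes $\lea XH$ to the sum over $h \sim h'$. For a given pair, $k$ is confined to an interval of length $2q/X$, on which $\sum_{k \ne 0} (k,q)^{1/2} \lea q/X + \sqrt q/M$. So the terms $k \ne 0$ contribute $\lea \sqrt q + N$ per pair.

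There are $O(H)$ pairs with $h' = \pm h$, and at most $2H^2/R \le 4L^2H^2/N$ other pairs. Let $\msU$ be the contribution of these other pairs and of $k \ne 0$ to the sum over $h \sim h'$. Since $dN^2H/c = N$ and $q \le cM$,
\[
\frac{\|\bQ_d\|^2}{M^2N^2} \lea \frac MN + \frac{\sqrt{cM} + N}{MN} + \frac{dR}{cM^2}\,\msU .
\]
The first two terms are acceptable because $M^2 \ge N$. For the third, the bound per pair gives
\[
\frac{dR}{cM^2}\,\msU \lea \frac{c(\sqrt q + N)}{dM^2N^2} \le \frac{c(\sqrt c + N)}{M^2N^2}.
\]

Alternatively, write $\hat W$ as an integral in \eqref{eq:second}, so that the coefficient of $k$ no longer depends on $(h,h')$. Fix $f = (k,q)$ and replace $k$ by $fk$; then $0 < |k| \le K$ and $(k,r) = 1$. By Lemma \ref{lem:weber}, only pairs with $[y_h] \equiv [y_{h'}] \pmod f$ contribute. For these we have $y_h - y_{h'} = f_2z$ with $z \in \Z$ and $|z| \le q/R \le Z$, so the triples $(h,h',z)$ form a set $\mP$ as in Notation \ref{not:dual}. Since $y_h^2 + y_{h'}^2 = f_2^2z^2 + 2y_hy_{h'}$, the same lemma gives
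\[
\mC_q([y_h],[y_{h'}];fk) = \eta \sqrt{qf}\ \mF(w\bar k)\, e_r(Bz^2\bar k),
\]
where the unit $B$ depends only on $q,f$, and $\eta \ll 1$ only on $q,f,k$. Thus for some dual datum we have $\msU \lea \frac Xq \sqrt{qf}\, K \msT = 2XM^{-2}\sqrt r\, \msT$. As $RX \ll M^3$, this gives $\frac{dR}{cM^2}\msU \lea \msR$.
\end{proof}

\section{Counting and exponential sums}

We keep Notation \ref{not:dual}. For $n \in \{3,6\}$, let $\E_\bk$ denote $K^{-2n}$ times the sum over $\bk = (k_1,\ldots,k_{2n})$ with $0 < |k_i| \le K$ and $(k_i,r) = 1$. Put
\[
\xi(\bk) := B(\bar k_1 + \cdots + \bar k_{2n}) \in \Z/r\Z.
\]
Let $g(\bk)$ be the product of the primes $p \mid r_1$ for which the indices can be matched into $n$ pairs $\{i,j\}$ with $k_i \equiv \pm k_j \pmod p$.

\subsection{Sums of products}

\begin{lemma}\label{lem:products}
One has $\sum_{w \in (\Z/r_1\Z)^\times} \prod_{i=1}^{2n} \mF(w\bar k_i) \lea \sqrt{r_1\, g(\bk)}$.
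\end{lemma}

\begin{proof}
The sum factors over the primes $p \mid r_1$, and each factor is $O(p)$. So it suffices to show that
\[
\sum_{w \in \F_p^\times} \psi_p(uw) \prod_i \Kl_p(w^2\bar k_i^2) \ll \sqrt p
\]
for all $u$, if $p$ is odd and some value occurs an odd number of times among the $\bar k_i^2$. Let $a_1,\ldots,a_s$ be the distinct values. By Katz's theorems, the direct sum of the Kloosterman sheaves $[\times a_j]^*\mathcal{K}\ell_2$ has geometric monodromy group $\SL_2^s$; see \cite[Example 2.3 and Lemma 2.4]{FKM}. This group is connected, so it is unchanged by pullback along $w \mapsto w^2$.

Up to sign, the product over $i$ is the trace function of a tensor product on which the element $-1$ of one factor $\SL_2$ acts as $-1$. Such a representation of $\SL_2^s$ has no one-dimensional constituent. Hence $H^2_c$ vanishes after any Artin--Schreier twist. The conductors are bounded, so Deligne's theorem, in the form \cite[Proposition 1.1]{FKM}, gives the claim.
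\end{proof}

\subsection{Counting the variables \texorpdfstring{$k_i$}{k}}

\begin{lemma}\label{lem:tuples}
Suppose that $K^3 \ll r$, and let $g \mid r_1$.
\begin{itemize}
\item[$(i)$] If $\mathcal A \subset [-K,K]$ consists of integers coprime to $r$, then $\bar k_1 + \bar k_2 \equiv \bar k_3 + \bar k_4 \pmod r$ has $\lea |\mathcal A|^2$ solutions in $\mathcal A^4$.
\item[$(ii)$] $\E_\bk \one_{g \mid g(\bk)} \lea \min(g,K)^{-n}$.
\item[$(iii)$] If $n = 6$ and $g \le K$, then $\E_\bk \one_{g \mid g(\bk)} \one_{\xi(\bk) = 0} \lea K^{-2}g^{-4}$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ Put $s = k_1+k_2$ and $P = k_1k_2$. If $s = 0$, then $k_4 \equiv -k_3$, which gives $O(|\mathcal A|^2)$ solutions. Otherwise $sk_3k_4 - P(k_3+k_4) = jr$ with $j \ll 1$, so
\[
(sk_3 - P)(sk_4 - P) = P^2 + sjr.
\]
If the right-hand side is nonzero, there are $\lea 1$ pairs $(k_3,k_4)$. If it is zero, one of $k_3,k_4$ is fixed, and the congruence leaves $O(1)$ choices for the other.

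$(ii)$ For each $p \mid g$ fix the matching and the signs, in $\lea 1$ ways altogether. Let $g_i$ be the product of the $p \mid g$ for which $i$ is matched with a smaller index. Then $g_i \mid g$ and $\prod_i g_i = g^n$. Choosing $k_1,k_2,\ldots$ in turn gives $\ll K^{2n} \prod_i \min(g_i,K)^{-1}$ tuples. If $\min(g,K) = g^\theta$ with $0 \le \theta \le 1$, then $\min(g_i,K) \ge g_i^\theta$, and the claim follows.

$(iii)$ The tuple $\bk$ lies in one of $\lea g^6$ classes modulo $g$. In each class we fix eight coordinates in $O((K/g)^8)$ ways. By orthogonality of characters, H\"older's inequality and $(i)$, the congruence $\xi(\bk) = 0$ leaves $\lea (K/g)^2$ choices for the other four.
\end{proof}

\subsection{Counting the pairs \texorpdfstring{$(h,h')$}{(h,h')}}
Quadratic congruences to square-full moduli can have many solutions. We compensate for this with the weight
\[
Y = Y(h,h') := 1 + \frac Hq\,(h^2 - h'^2, q).
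\]

\begin{lemma}\label{lem:pairs}
Fix $z$, and for $(h,h',z) \in \mP$ write $P = hh'$ and $D = h'-h$.
\begin{itemize}
\item[$(i)$] The sum of $1/Y$ over the triples with a given value of $D$ is $\lea 1$.
\item[$(ii)$] Let $\Lambda \subset \Z^2$ be a lattice of index $\Delta \le c^{O(1)}$. The sum of $1/Y$ over the triples with $(P,D)$ in a given coset of $\Lambda$ is $\lea 1 + (H^3/\Delta)^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ By \eqref{eq:P} we have $(f_2z,q) = (D,q)$, and $P$ is determined modulo $Q := q/(D,q)$. With $s = h+h'$, the same is true of $s^2 = D^2 + 4P$. Fix $g = (s,Q)$ and one solution $s_0$ with this gcd. For each $p^j \,\|\, Q$, any other solution satisfies $s \equiv \pm s_0$ modulo $p^j/(p^j,2s_0)$. So there are $\lea 1 + Hg/Q$ solutions with this $g$. This number equals $Y$, because $(Ds,q) = (D,q)\,g$.

$(ii)$ Let $T = (H^3/\Delta)^{1/2}$. By Minkowski's theorem, the dual lattice of $\Lambda$ contains a vector $(u,v) \ne 0$ with $|u| \le T/H^2$ and $|v| \le T/H$. On our coset, $uP + vD$ is fixed modulo $1$ and is $O(T)$, so it takes $O(1+T)$ values $t$. Fix $t$, and multiply by $\Delta$ to make $u,v,t$ integers. If $u = 0$, then $D$ is fixed and $(i)$ applies. Otherwise
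\[
(uh+v)(uh'-v) = ut - v^2.
\]
If the right-hand side is nonzero, there are $\lea 1$ solutions. If it is zero, one of $h,h'$ is fixed. The other is then determined modulo $q \ge H$ by $A(\bar h - \bar h') \equiv f_2z$.
\end{proof}

\subsection{A multiplicative congruence}

\begin{lemma}\label{lem:mult}
If $UV \ll r$, then $u^2v \equiv u_1^2v_1 \pmod r$ has $\lea UV$ solutions in positive integers $u,u_1 \le U$ and $v,v_1 \le V$.
\end{lemma}

\begin{proof}
Let $g_1,g_2$ be the largest divisors of $u,v$ composed of primes dividing $r$. There are $\lea 1$ possible pairs $(g_1,g_2)$. By Cauchy--Schwarz we may assume that $(u_1,v_1)$ gives the same pair. With $Q = r/(r,g_1^2g_2)$, the number of such solutions is at most
\[
\frac1{\phi(Q)} \sum_{\chi \pmod Q} \Big|\sum_{u \le U/g_1} \chi^2(u)\Big|^2\, \Big|\sum_{v \le V/g_2} \chi(v)\Big|^2 .
\]
The $\lea 1$ real characters contribute $\lea U^2V^2/r \ll UV$. For the others we use Cauchy--Schwarz and the bound
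\[
\frac{1}{\phi(Q)} \sum_{\chi \ne \chi_0} \Big|\sum_{n \le x} \chi(n)\Big|^4 \ll Q^{o(1)}x^2
\]
of Cochrane and Shi \cite{CS}, valid for all $Q$ and $x$. Since $\chi \mapsto \chi^2$ has fibres of size $\lea 1$, they also contribute $\lea UV$.
\end{proof}

\section{Bounds for the dual sums}

From now on $A \leL B$ means $A \ll L^{O(1)} c^{o(1)} B$, with an absolute exponent of $L$. This section proves the following estimate.

\begin{proposition}\label{prop:R}
Let $\vartheta$ be as in Theorem \ref{thm:main}, and suppose that $L \le c^{1/100}$ and $c^\vartheta \le N \le Lc^{3/8}$. Then every dual datum satisfies $\msR \leL (c^\vartheta/N)^3$.
\end{proposition}

\subsection{The H\"older step}
Put $\Pi := H^2/N = c^2/(d^2N^3)$ and $\rho := r/c \le d/f$. Then
\begin{equation}\label{eq:sigma}
\msR = L\, \frac{c^{3/2}}{N^4}\, \sigma, \qquad \text{where} \quad \sigma := \frac{\sqrt\rho}{d} \cdot \frac{\msT}{\Pi}.
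\end{equation}
Trivially $\msT \leL \Pi$, so $\sigma \leL (df)^{-1/2}$. If $df > c^{1/20}$, this gives $\msR \leL c^{59/40}N^{-4} \le (c^{31/84}/N)^4$, which suffices. We therefore assume $df \le c^{1/20}$, and also that $c$ is large. Then $c^{19/20} \le r \le q \le c^{21/20}$, and
\begin{equation}\label{eq:sizes}
N^2 \le r \le q \le N^3, \qquad N \le H \le \frac qN, \qquad 2H \le Z, \qquad HZ \ge q, \qquad \frac r{N^2} \le K \ll r^{1/3}.
\end{equation}
In particular $Z/K \leL Nf$, and $z \ne 0$ for every triple in $\mP$.

Summing over $h'-h$ and $h'+h$ gives $\sum_\mP Y \lea |\mP| + H^3/q \leL \Pi$. By H\"older's inequality, $\msT^6 \leL \Pi^5 \msM$, where
\[
\msM := \sum_{(h,h',z) \in \mP} \frac{|\mS(w,z)|^6}{Y} = \sum_{w,z} \lambda(w,z)\, |\mS(w,z)|^6 .
\]
Here $w$ runs over $(\Z/r_1\Z)^\times$, $|z| \le Z$, and $\lambda(w,z)$ is the sum of $1/Y$ over the triples with the given $w$ and $z$. Thus
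\begin{equation}\label{eq:sigma-M}
\sigma^6 \leL \frac{\rho^3N^3}{d^4c^2}\, \msM.
\end{equation}

Since $\bar{\mF(x)} = \mF(-x)$, there are coefficients $|\eta(\bk)| \le 1$, indexed by $6$-tuples, such that
\begin{equation}\label{eq:expand}
|\mS(w,z)|^6 = \E_\bk\, \eta(\bk)\, e_r\big(\xi(\bk)z^2\big) \prod_{i=1}^6 \mF(w\bar k_i).
\end{equation}
Put
\[
\Theta(x) := \one_{r \mid x} + \Big| \frac1K \sum_{\substack{0 < |k| \le K \\ (k,r) = 1}} e_r(Bx\bar k) \Big|^4 .
\]
Then $\Theta \ll 1$ and $\E_\bk\, e_r(\xi(\bk)x) \ll \Theta(x)$. Lemma \ref{lem:tuples}$(i)$ gives $\sum_{x \pmod r} \Theta(x) \lea r/K^2$. A nonzero integer is a difference of two squares in $\lea 1$ ways, so by \eqref{eq:sizes},
\begin{equation}\label{eq:Theta}
\sum_{|z|,|z_1| \le Z} \Theta(z^2 - z_1^2) \lea Z + \Big(1 + \frac{Z^2}{r}\Big) \frac r{K^2} \leL N^2f^2.
\end{equation}

\subsection{A first bound for \texorpdfstring{$\msM$}{M}}

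\begin{lemma}\label{lem:M1}
One has $\msM \leL \big(r_1^{1/2} + (H^3/q)^{1/2}\big)\, Nf\, \big(1 + N^4r^{-3/2}\big)$.
\end{lemma}

\begin{proof}
Given $w$ and $z$, the product $P = hh'$ is fixed modulo $r_1$, and $P$ determines $D = h'-h$ modulo $q$. So Lemma \ref{lem:pairs}$(ii)$ gives $\lambda(w,z) \lea 1 + (H^3/(qr_1))^{1/2}$.

Let $G(\xi) := \sum_{|z| \le Z} e_r(\xi z^2)$. By \eqref{eq:expand} and Lemma \ref{lem:products},
\[
\sum_{w,z} |\mS(w,z)|^6 \lea \sqrt{r_1} \sum_{g \mid r_1} \sqrt g\ \E_\bk \one_{g \mid g(\bk)}\, |G(\xi(\bk))|.
\]
From \eqref{eq:Theta} we have $\E_\bk |G(\xi(\bk))|^2 \leL N^2f^2$. By Cauchy--Schwarz and Lemma \ref{lem:tuples}$(ii)$, a term with $g \le K^3$ is $\leL \sqrt g \min(g,K)^{-3/2} Nf \le Nf$. A term with $g > K^3$ is $\lea \sqrt r\, ZK^{-3} \leL Nf \cdot N^4r^{-3/2}$.
\end{proof}

\subsection{A second bound for \texorpdfstring{$\msM$}{M}}\label{subsec:second}

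\begin{lemma}\label{lem:M2}
One has $\msM^2 \leL HqNf^2 \big(\Gamma r_1^{-1/2} + N^{12}r^{-5}\big)$ with $\Gamma = (N^4/r)^{1/8}$. If $c$ is prime, this holds with $\Gamma = 1$.
\end{lemma}

\begin{proof}
For $\xi \in \Z/r\Z$, consider the averages over $6$-tuples
\[
\pi(\xi) := \frac1r + \E_\bk \one_{\xi(\bk) = \xi}, \qquad \Phi_\xi(w) := \E_\bk \one_{\xi(\bk) = \xi}\, \eta(\bk) \prod_{i=1}^6 \mF(w\bar k_i).
\]
By \eqref{eq:expand}, $\msM = \sum_{w,\xi} \Phi_\xi(w) \sum_z \lambda(w,z) e_r(\xi z^2)$. We apply Cauchy--Schwarz in $(w,\xi)$ with the weight $\pi(\xi)$. Since $\sum_\xi \pi(\xi) e_r(\xi x) \ll \Theta(x)$, this gives $\msM^2 \ll \msD\msE$, where
\[
\msD := \sum_{w,\xi} \frac{|\Phi_\xi(w)|^2}{\pi(\xi)}, \qquad \msE := \sum_{w,z,z_1} \lambda(w,z) \lambda(w,z_1)\, \Theta(z^2 - z_1^2).
\]

\emph{Bounding $\msD$.} We expand the square into $12$-tuples $\bk = (\bk',-\bk'')$ with $\xi(\bk') = \xi(\bk'') = \xi$, so that $\xi(\bk) = 0$, and apply Lemma \ref{lem:products}. The tuples with $g(\bk) \le \Gamma^2$ contribute $\lea \sqrt{r_1}\, \Gamma \sum_\xi \pi(\xi) \ll \sqrt{r_1}\,\Gamma$. As $\pi(\xi) \ge 1/r$, the others contribute
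\[
\lea r\sqrt{r_1} \sum_{g \mid r_1,\ g > \Gamma^2} \sqrt g\ \E_\bk \one_{g \mid g(\bk)} \one_{\xi(\bk) = 0}.
\]
By Lemma \ref{lem:tuples}$(ii)$, the terms $g > K$ give $\lea rr_1K^{-6}$. If $c$ is prime, then $r_1 = c$ and there are no other terms. In general, by Lemma \ref{lem:tuples}$(iii)$, the terms $g \le K$ give $\lea \sqrt{r_1}\, rK^{-2}\Gamma^{-7} \le \sqrt{r_1}\,\Gamma$. Hence
\begin{equation}\label{eq:D}
\msD \lea \sqrt{r_1}\,\Gamma + r_1N^{12}r^{-5}.
\end{equation}

\emph{Bounding $\msE$.} Since $Z \leL q/N$, the lemma follows from \eqref{eq:D} once we show that
\begin{equation}\label{eq:E}
\msE \leL \frac{HZ}{r_1}\, N^2f^2.
\end{equation}
The sum $\msE$ runs over pairs of triples in $\mP$ with the same $w$, each triple having weight $1/Y$. Let $(P,D,z)$ and $(P_1,D_1,z_1)$ be their coordinates as in Lemma \ref{lem:pairs}. Then $P \equiv P_1 \pmod{r_1}$, so \eqref{eq:P} gives
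\begin{equation}\label{eq:DD}
A \cdot (D,D_1) \equiv f_2P \cdot (z,z_1) \pmod{r_1}.
\end{equation}
By \eqref{eq:Theta}, any family of pairs which has total weight $\lea HZ/r_1$ for each fixed $(z,z_1)$ is acceptable in \eqref{eq:E}.

\emph{Case 1: $(D,D_1)$ is not proportional to $(z,z_1)$.} Fix $(z,z_1)$. Both vectors lie in the lattice $\Z(z,z_1) + r_1\Z^2$, which has index at least $r_1$. The convex hull of $\pm(z,z_1)$ and $[-2H,2H]^2$ has area $O(HZ)$. If this case occurs, the hull contains two independent lattice vectors, so it contains $O(HZ/r_1)$ lattice points. By Lemma \ref{lem:pairs}$(i)$ each of them carries weight $\lea 1$, which is acceptable.

\emph{Case 2: the two vectors are proportional.} Write $(z,z_1) = u(\ell,\ell_1)$ and $(D,D_1) = j(\ell,\ell_1)$ with $u \ge 1$ and coprime nonzero $\ell,\ell_1$. By symmetry let $|\ell_1| \le |\ell|$. Given $(z,z_1)$, the first triple determines $D_1$, so the second triple carries weight $\lea 1$. In particular, the terms with $|\ell| = 1$ contribute $\lea |\mP| \leL H^2/N$, which is acceptable since $r_1 \le N^3$.

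By coprimality, \eqref{eq:DD} gives $Aj \equiv f_2uP \pmod{r_1}$. So $(P,D) = (P,\ell j)$ lies in a lattice of index $|\ell|r_1$. By Lemma \ref{lem:pairs}$(ii)$, the total weight for fixed $(z,z_1)$ is
\begin{equation}\label{eq:prop-weight}
\lea 1 + \Big(\frac{H^3}{|\ell|r_1}\Big)^{1/2}.
\end{equation}
If $|\ell| > r/Z$, this is $\ll HZ/r_1$ by \eqref{eq:sizes}, which is acceptable.

It remains to treat dyadic ranges $\ell_0 < |\ell| \le 2\ell_0$ with $1 \le \ell_0 \le r/Z$. Here $z^2 - z_1^2 = u^2v$, where $u \le Z/\ell_0$ and $v = \ell^2 - \ell_1^2 \in [1,4\ell_0^2]$. Each $v$ arises from $\lea 1$ pairs $(\ell,\ell_1)$. By Cauchy--Schwarz and Lemma \ref{lem:mult},
\[
\sum_{u,v} \Theta(u^2v) \lea (Z\ell_0)^{1/2} \Big(\sum_{x \pmod r} \Theta(x)^2\Big)^{1/2} \lea \frac{(Z\ell_0r)^{1/2}}{K}.
\]
Multiplying by \eqref{eq:prop-weight}, we find that such a range contributes
\[
\lea \frac rK + \frac1K \Big(\frac{ZH^3r}{r_1}\Big)^{1/2} \le \frac rK\Big(1 + \frac{HZ}{r_1}\Big) \ll \frac{HZ}{r_1}\,N^2.
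\]
This proves \eqref{eq:E}.
\end{proof}

\subsection{Combining the bounds}

\begin{proof}[Proof of Proposition \ref{prop:R}]
Insert Lemma \ref{lem:M1} into \eqref{eq:sigma-M}. We have $r_1 \le c_1$, $H^3/q \le c^2/N^3$ and $N^4 \leL c^{3/2}$, so
\[
\sigma^6 \leL \frac{\rho^3f}{d^4}\big(1 + \rho^{-3/2}\big) \cdot \frac{N^4}{c^2} \Big(c_1^{1/2} + \frac c{N^{3/2}}\Big).
\]
The first factor is $O(1)$, because $\rho \le d/f$. By \eqref{eq:sigma} we obtain
\begin{equation}\label{eq:R1}
\msR^6 \leL \frac{c^{15/2}}{N^{20}c_2^{1/2}} + \frac{c^8}{N^{43/2}}.
\end{equation}

Next insert Lemma \ref{lem:M2} into \eqref{eq:sigma-M}. Since $HqN = c^2\rho f/d$, $r_1 \ge c_1/(df)$ and $\rho \le d/f$,
\[
\sigma^{12} \leL \frac{\rho^7f^3}{d^9} \cdot \frac{N^6}{c^2} \Big(\frac{\Gamma}{r_1^{1/2}} + \frac{N^{12}}{\rho^5c^5}\Big) \leL \frac{N^6}{c^{5/2}} \bigg( \Big(\frac{N^4}{c}\Big)^{1/8} c_2^{1/2} + f \bigg).
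\]
We have $f \le c^{1/20} \le (N^4/c)^{1/8}$, so the term $f$ can be dropped. If $c$ is prime, then $d = f = \Gamma = 1$, and the last bracket can be replaced by $1$. Therefore
\begin{equation}\label{eq:R2}
\msR^{12} \leL \frac{c^{123/8}c_2^{1/2}}{N^{83/2}} \quad \text{for all } c, \qquad\qquad \msR^{12} \leL \frac{c^{31/2}}{N^{42}} \quad \text{for prime } c.
\end{equation}
This gives $\msR \leL (c^{31/84}/N)^{7/2}$ for prime $c$, and $\msR \leL (c^{123/332}/N)^{83/24}$ for square-free $c$.

Now let $c$ be arbitrary. If the second term of \eqref{eq:R1} is the larger one, then $\msR \leL (c^{16/43}/N)^{43/12}$. Otherwise we multiply \eqref{eq:R1} by \eqref{eq:R2}, which eliminates $c_2$ and gives $\msR^{18} \leL c^{183/8}N^{-123/2}$. That is, $\msR \leL (c^{61/164}/N)^{41/12}$. Since $\frac{61}{164} < \frac{16}{43}$, the proposition follows.
\end{proof}

\section{Bounds for bilinear forms with Kloosterman sums}

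We first reduce both theorems to bounds for $\|\bS\|$. Fix $g = (m,c)$, so that the condition $(m,n,c) = 1$ becomes $(n,g) = 1$. If $p \mid g$ and $p^2 \mid c$ for some prime $p$, then $S(am,n;c) = 0$. Otherwise $g$ is square-free and coprime to $c/g$, and twisted multiplicativity gives
\[
S(am,n;c) = \pm S(a\bar g^2m,n;c/g), \qquad (m,c/g) = 1,
\]
with a sign depending only on $g$. If $c/g$ is not admissible, we fix $m$ and $n$ modulo $32$ and remove the power of $2$ in the same way. So it suffices to bound $\|\bS\|$ for every admissible modulus $c' \mid c$. Note that $\|\bS\| \lea N\sqrt{c'}$ by Weil's bound.

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
If $N < c^{3/8}$ or $c' < N$, Weil's bound is enough. Otherwise take $M = \lceil c^{1/2}N^{-1/3} \rceil$, so that $\sqrt N \le M \le N$. We apply Proposition \ref{prop:dual} to $c'$, with the first entry of the minimum. Since $c' \le c$ and $N \le \sqrt c$,
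\[
\|\bS\|^4 \lea N^4c^2 \Big( \frac MN + \frac{c^{1/2}}{M^{1/2}N} + \frac{c^{3/2}}{M^2N^2} \Big) \ll N^{8/3}c^{5/2}.
\]
This is the required bound under the condition $(m,n,c) = 1$, which is removed below for $\mJ = \mI$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $N \le c^\vartheta$ or $c' \le c^{9/10}$, Weil's bound is enough, provided that $\delta \le 1/20$. Otherwise $N \le c'$, and $c'$ is square-free or prime whenever $c$ is. The bound \eqref{eq:main} increases with the modulus. So we may rename $c'$ as $c$, and assume that $c$ is admissible and $c^\vartheta \le N \le c$.

Put $T := N/c^\vartheta \in [1,c]$ and $M := \lceil NT^{-4\delta} \rceil$, where $\delta \le 1/400$. Then $M^2 \ge N$, $L \asymp T^{4\delta}$ and $L \le c^{1/100}$. We claim that every term in the bracket of Proposition \ref{prop:dual} is $\lea 1/L$.

The first term equals $1/L$. The second is $L^{1/2}c^{1/2}N^{-3/2} \le L^{1/2}c^{-3/56} \le 1/L$. If $N > Lc^{3/8}$, the first entry of the minimum is
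\[
L^2\Big(\frac{c^{3/2}}{N^4} + \frac{c}{N^3}\Big) \ll \frac1L.
\]
If $N \le Lc^{3/8}$, Proposition \ref{prop:R} gives $\sup\msR \lea L^{O(1)}T^{-3}$, which is $\ll 1/L$ for a small enough absolute constant $\delta$. Hence $\|\bS\| \lea N\sqrt c\, T^{-\delta}$, and \eqref{eq:main} follows.

Finally let $\mJ = \mI$. For the terms with $(m,n,c) = g$ we have
\[
S(am,n;c) = \frac{\phi(c)}{\phi(c/g)}\, S\Big(a\frac mg, \frac ng; \frac cg\Big), \qquad \frac{\phi(c)}{\phi(c/g)} \le g.
\]
We apply the bounds already proved with $(\lfloor N/g \rfloor, c/g)$ in place of $(N,c)$. In each of the two theorems this lowers the bound by a factor of at least $g$. Summing over $g \mid c$ removes the coprimality condition from both.
\end{proof}

\end{document}
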